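\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{defn}{Definition}
\theoremstyle{definition}
\newtheorem{procedure}{Procedure}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\title{Nearly perfect matchings in hypergraphs of unbounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Call a fractional matching of an $n$-vertex hypergraph $q$-diffuse if, for every non-empty
vertex set $S$, the edges containing $S$ have total weight at most $q^{|S|-1}$. We show that
if $q=o(\log^{-10}n)$, then such a fractional matching can be rounded to a matching with
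asymptotically no loss, whatever the sizes of the edges. We obtain versions of the
Frankl--R\"odl--Pippenger and Pippenger--Spencer theorems with no restriction on the rank.
More generally, for every hypergraph, a linear program determines the expected matching number
of a $p$-random vertex set, up to a factor $1+o(1)$, an additive $1/n$ and a polylogarithmic
change in the parameter of the program.
\end{abstract}

\section{Introduction}
The subject of this paper goes back to R\"odl \cite{R}, Frankl and R\"odl \cite{FR}, and
Pippenger. Their work shows that, for fixed $k$, a $D$-regular $k$-uniform hypergraph with
codegrees $o(D)$ has a nearly perfect matching and a nearly perfect cover. We address the problem
of finding a codegree condition that gives the same conclusions for edges of any size.

We recall only the closest results; see \cite{KKKMO} for a survey. Pippenger and Spencer
\cite{PS} proved that the chromatic index of such a hypergraph is $(1+o(1))D$, and Kahn \cite{K}
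replaced regularity by the existence of a suitable fractional matching. Vu \cite{V} and Gould
and Kelly \cite{GK} used the degrees of larger vertex sets to improve the error terms. The rank
is bounded in all of these results. Alon, Bollob\'as, Kim and Vu \cite{ABKV} allowed it to grow.
They found nearly perfect covers when the codegrees are $o(D/(e^{2k}\log D))$, a condition that
forces $k=O(\log n)$ on $n$ vertices. They also showed that even codegree one is not enough once
$k\ge 4\log D$ and $k/\log D$ is large. Another covering theorem for slowly growing edges appears
in \cite{FGKMT}.

Much larger edges arise whenever one packs spanning structures, and such problems have been
treated one structure at a time. In contrast, the existence of a \emph{single} edge inside a
random vertex set is understood for all ranks, up to a logarithm, by the theorems of Frankston,
Kahn, Narayanan and Park \cite{FKNP} and Park and Pham \cite{PP}. See \cite{O} for a large
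deviation version. We prove a corresponding result for the matching number.

A hypergraph $H$ is a family of non-empty subsets of a finite set $V$. Let $\nu(H)$ be its
matching number, $\chi'(H)$ its chromatic index, and $\deg(S)$ the number of edges containing
$S$. For $X\subseteq V$, let $H[X]$ consist of the edges inside $X$, and let $\cov(X)$ be the
least number of edges of $H$ whose union contains $X$. The random set $V_p$ contains each vertex
independently with probability $p$. Throughout, $n$ is sufficiently large and
\[
|V|\le n,\qquad L=\log n,\qquad \frac1n\le\eps\le\frac1{10},\qquad K=C\eps^{-5}L^{10},
\]
where $C$ is a sufficiently large absolute constant.

\begin{defn}
For $w:H\to[0,\infty)$ put $w[S]=\sum_{A\supseteq S}w(A)$ and $w(H)=\sum_Aw(A)$. The weighting
$w$ is \emph{$q$-diffuse} if
\[
w[S]\le q^{|S|-1}\qquad\text{for every non-empty }S\subseteq V.
\]
It is \emph{perfect} if $w[\{v\}]=1$ for all $v\in V$. Let $\lambda_q(H)$ be the maximum of
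$w(H)$ over all $q$-diffuse $w$.
\end{defn}
The case $|S|=1$ says that $w$ is a fractional matching, so $w(H)\le n$. Our main result is the
following.

\begin{thm}\label{th1}
For every hypergraph $H$ and every $0<p\le1$,
\[
(1-\eps)\,p\,\lambda_{p/K}(H)-\frac1n\ \le\ \E\,\nu(H[V_p])\ \le\ p\,\lambda_p(H).
\]
Moreover, if $w$ is $(1/K)$-diffuse, then there is a random matching of $H$ that contains each
edge $A$ with probability exactly $(1-2\eps)w(A)$.
\end{thm}

In particular, if $H$ is $D$-regular and $\deg(S)\le DK^{-(|S|-1)}$ for all non-empty $S$, then
some matching covers at least $(1-2\eps)|V|$ vertices. There are companion results for covers
and colorings.

\begin{thm}\label{th2}
If $H$ has a perfect $(1/K)$-diffuse weighting $w$, then $\cov(V)\le(1+\eps)w(H)$.
\end{thm}

\begin{thm}\label{th3}
If $\deg(S)\le DK^{-4(|S|-1)}$ for all non-empty $S$, then $\chi'(H)\le(1+8\eps)D$.
\end{thm}

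We have not optimized the exponents in $K$, but Theorem \ref{th1} needs $K$ to be at least of
order $\log n$ (Section \ref{ex}). Since $K$ depends on $n$, our theorems do not contain the
results for small rank quoted above.

\section{Proof overview and organization}
Put $\delta=\eps/20$ and $\rho=n^{-10}$. We select edges one at a time, as follows.

\begin{procedure}
The input is a number $q$, a positive integer $M$, and a rule that determines a $q$-diffuse
weighting $w_i$ from the earlier choices $A_1,\dots,A_{i-1}$.
\begin{enumerate}[\bf(1)]
\item For $i=1,\dots,M$, let $A_i$ equal $A\in H$ with probability $\rho w_i(A)$, and let
$A_i=\emptyset$ with the remaining probability.
\item Output $U=A_1\cup\dots\cup A_M$.
\end{enumerate}
\end{procedure}

Each vertex lies in $U$ with probability at most $M\rho$. The central point is that $U$ fits
inside a binomial random set of almost exactly this density.

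\begin{lemma}\label{main}
There is an absolute constant $c_0>0$ with the following property. Suppose that
$t=M\rho\le\delta$ and $n^{-9}\le q\le c_0\delta^3t/L^8$.
\begin{enumerate}[\bf(a)]
\item For any rule, Procedure 1 can be coupled with a copy $X$ of $V_{(1+6\delta)t}$ so that
$U\subseteq X$ with probability at least $1-n^{-8}$.
\item If $w$ is perfect and $q$-diffuse, then
$\E\cov(V_{(1-4\delta)t})\le(1+3\delta)t\,w(H)+n^{-6}$.
\end{enumerate}
\end{lemma}

We also show that deleting a sparse random set does little harm to a diffuse weighting. For
$c:H\to[0,1]$ write $c\cdot w=\sum_Ac(A)w(A)$. Given $c$ and $q$, let $\Lambda(Y)$ be the maximum
of $c\cdot w'$ over all $2q$-diffuse weightings $w'$ supported on edges disjoint from $Y$. The
function $\Lambda$ is decreasing and takes values in $[0,n]$.

\begin{lemma}\label{delete}
Let $\tau_0=\delta^2/(400L^2)$ and let $K_0$ be the constant of Fact \ref{spread} below. If
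$q\ge n^{-9}$, $K_0qL\le\tau\le\tau_0$ and $w$ is $q$-diffuse, then
\[
\E\Lambda(V_\tau)\ge(1-2\delta)\,c\cdot w-n^{-8}.
\]
\end{lemma}

To prove Theorem \ref{th1}, we let $w_i$ be an optimal weighting that avoids the earlier edges.
Lemma \ref{main}(a) is then used twice. Together with Lemma \ref{delete}, it shows that the
optimum stays large. It also places the resulting matching inside a sparse random set. Finally
we split $V_p$ into such sets by random labels. Splitting by random labels and packing the
pieces separately is a device used for Hamilton cycles and perfect matchings in
\cite{FK,BF,FV}.

To prove Lemma \ref{main}, we draw each $A_i$ from a small random pool of vertices. After each
step we add a few vertices, so that the pool is again exactly binomial and is independent of all
edges chosen so far. The additions are accounted for by the online sprinkling of Ferber and Vu
\cite{FV}. The main work is to show that no vertex is added too often. A coupling of a spread
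set together with an independent reserve to a binomial set was also proposed by Tran \cite{T}.

The rest of this section gives examples and tools. The two parts of Lemma \ref{main} are proved
in Sections \ref{parta} and \ref{partb}, Lemma \ref{delete} in Section \ref{secdel}, and the
theorems in Section \ref{finish}.

\subsection{Examples}\label{ex}
Let $V$ be the set of triples of $[N]$, where $N\equiv1,3\pmod 6$ is large, and let $H$ consist
of the Steiner triple systems on $[N]$. The edges have size of order $|V|^{2/3}$. By
\cite{JP,Ke}, there is a random system $A$ with $\P(S\subseteq A)\le(b/N)^{|S|}$ for all $S$,
where $b\ge1$ is a constant. Permute its points at random and multiply its law by $N-2$. The
result is perfect and $(b^2/N)$-diffuse. By Theorem \ref{th1} and Markov's inequality, if
$p\ge(\log^{11}N)/N$, then with high probability almost all triples of $V_p$ can be partitioned
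into Steiner triple systems.

Next let $H$ be the complete $k$-partite $k$-uniform hypergraph with parts of size $k$, so that
$n=k^2$. The constant weighting shows that $\lambda_{1/k}(H)=k$. For $p=(\log k)/(2k)$, the set
$V_p$ meets every part with probability $\exp(-k^{1/2-o(1)})$. Thus $\E\nu(H[V_p])\to0$, although
$p\lambda_{1/k}(H)\to\infty$. So Theorem \ref{th1} fails with $K=(\log n)/4$.

\subsection{Known results}
\begin{fact}[\cite{FKNP}]\label{spread}
There is an absolute constant $K_0\ge1$ such that the following holds. Let $A$ be a random subset
of a finite set $V'$, with $|A|\le n$ and $\P(S\subseteq A)\le q^{|S|}$ for all $S$. If
$K_0q\log n\le z\le1$, then $V'_z$ contains a set from the support of $A$ with probability at
least $1/2$. The size of $V'$ is arbitrary.
\end{fact}

\begin{fact}[Bonami's inequality; see \cite{OD}]\label{bonami}
If $h$ is a polynomial of degree at most $j$ in independent uniform signs, and $r\ge2$, then
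$\|h\|_r\le r^{j/2}\|h\|_2$.
\end{fact}

\begin{fact}[\cite{L}]\label{lovasz}
If $x:H\to[0,\infty)$ satisfies $x[\{v\}]\ge1$ for all $v\in X$, then $\cov(X)\le(1+L)x(H)$.
\end{fact}

\begin{fact}\label{chernoff}
Let $d_1,\dots,d_M\in[0,z]$ be adapted to a filtration $(\cF_i)$. Put $d=\sum_id_i$ and
$m=\sum_i\E[d_i\mid\cF_{i-1}]$. Each of the events
\[
\{d\ge(1+3\delta)t,\ m\le(1+\delta)t\},\qquad\{d\le(1-3\delta)t,\ m\ge(1-\delta)t\}
\]
has probability at most $\exp(-\delta^2t/(2z))$.
\end{fact}
This is the martingale form of the Chernoff bound. It follows from
$\E\exp(\theta d/z-(e^\theta-1)m/z)\le1$ with $\theta=\pm\delta$.

\subsection{A smoothing inequality}
The next two lemmas are crude forms of the hypercontractive and level-$j$ inequalities for
global functions. They follow Keevash, Lifshitz, Long and Minzer \cite{KLLM} and Keller,
Lifshitz and Marcus \cite{KLM}. We prove the versions that we need. From now on,
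\[
r=2\lceil10L\rceil,\qquad \eta=\left(\frac{\delta}{288r^3}\right)^2.
\]
Let $x_v$, $v\in V$, be independent Bernoulli variables with mean $s\in(0,1)$. Every function of
them can be written as $h=\sum_Ta_T\prod_{v\in T}(x_v-s)$. Let $h_j$ be the sum of the terms with
$|T|=j$, and put
\[
\partial_Sh=\sum_{T\supseteq S}a_T\prod_{v\in T\setminus S}(x_v-s),\qquad
\|h\|_*=\max_S\|\partial_Sh\|_2 .
\]

\begin{lemma}\label{moment}
If $h=h_j$, then $\|h\|_r\le(2r^{3/2})^j\|h\|_*$.
\end{lemma}
\begin{proof}
Let $\sigma^2=s(1-s)$, and let the $\xi_v$ be independent and uniform on $\{\sigma,-\sigma\}$.
We have $|\E(x_v-s)^k|\le\sigma^2$ for $k\ge2$, and $r$ is even. So for real $a,b$,
\begin{align*}
\E\left(a+\frac{b(x_v-s)}r\right)^r
&\le a^r+\sigma^2\sum_{k=2}^r\frac{|a|^{r-k}|b|^k}{k!}\\
&\le a^r+\sigma^2a^{r-2}b^2+\sigma^2b^r\le\E(a+b\xi_v)^r+\sigma^2b^r .
\end{align*}
Applying this to each variable in turn gives
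\[
r^{-rj}\,\E h^r\le\sum_S\sigma^{2|S|}\,\E\big[(\partial_Sh)(\xi)^r\big],
\]
where on the right each $x_v-s$ is replaced by $\xi_v$. This replacement preserves second
moments. By Fact \ref{bonami}, the right side is at most
\[
r^{rj/2}\|h\|_*^{r-2}\sum_S\sigma^{2|S|}\|\partial_Sh\|_2^2
=r^{rj/2}\|h\|_*^{r-2}\,2^j\|h\|_2^2\le2^jr^{rj/2}\|h\|_*^r.\qedhere
\]
\end{proof}

\begin{lemma}\label{flat}
Let $0<y\le1/2$ and $z=\eta y$. Let $\Omega\sim V_y$, and form $W\sim V_z$ by keeping each
element of $\Omega$ independently with probability $\eta$. Suppose that $f:2^V\to[0,n^{10}]$
satisfies
\begin{equation}\label{global}
\E\big[f(W)\one_{J\subseteq W}\big]\le(3z)^{|J|}\qquad\text{for all }J\subseteq V.
\end{equation}
Then $\big|\E[f(W)\mid\Omega]-\E f(W)\big|\le\delta$ with probability at least $1-n^{-20}$.
\end{lemma}
\begin{proof}
Expand $f$ with $s=z$ and let $r'=r/(r-1)$. The function $\partial_Sf$ is a signed sum of the
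functions $f(J\cup(W\setminus S))$ with $J\subseteq S$. By \eqref{global}, each of them has mean
at most $3^{|J|}(1-z)^{-|S\setminus J|}\le3^{|S|}$. Each is non-negative and at most
$n^{10}\le2^r$, so its $r'$-norm is at most $2\cdot3^{|S|}$. Hence
$\|\partial_Sf\|_{r'}\le2\cdot6^{|S|}$.

Choose $S$ with $|S|\le j$ attaining $\|f_j\|_*$, and put $h=\partial_Sf_j$. Then $h$ is the
part of $\partial_Sf$ of degree $j-|S|$, and $\|h\|_*\le\|f_j\|_*$. H\"older's inequality and
Lemma \ref{moment} give
\[
\|f_j\|_*^2=\E[h\,\partial_Sf]\le(2r^{3/2})^j\|f_j\|_*\cdot2\cdot6^j .
\]
Thus $\|f_j\|_*\le2(12r^{3/2})^j$.

Let $g=\E[f(W)\mid\Omega]$, expanded with $s=y$. Since
$\E[\one_{v\in W}-z\mid\Omega]=\eta(\one_{v\in\Omega}-y)$, the coefficients of $g_j$ are
$\eta^j$ times those of $f_j$. Also $y(1-y)\le z(1-z)/\eta$. Therefore
$\|g_j\|_*\le\eta^{j/2}\|f_j\|_*$, and Lemma \ref{moment} yields
\[
\|g-\E g\|_r\le\sum_{j\ge1}2\big(24r^3\sqrt\eta\big)^j=2\sum_{j\ge1}(\delta/12)^j\le\delta/3 .
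\]
By Markov's inequality, $\P(|g-\E g|>\delta)\le3^{-r}\le n^{-20}$.
\end{proof}

\subsection{Properties of $q$-diffuse weightings}
We can choose an edge with a prescribed law inside a binomial set, in such a way that the rest of
the set is never denser than a binomial set.

\begin{lemma}\label{couple}
Let $w$ be $q$-diffuse, where $q\ge n^{-9}$ and $K_0qL\le z\le1/2$. There are random sets
$A\subseteq W$ such that, with $B=W\setminus A$:
\begin{enumerate}[\bf(P1)]
\item $W\sim V_z$.
\item $\P(A=a)=\rho w(a)$ for each $a\in H$, and otherwise $A=\emptyset$.
\item $\P(v\in B\mid A,\,B\setminus\{v\})\le z$ for every $v$.
\item $\P(v\in A,\ I\subseteq W)\le\rho(q+z)^{|I|}$ whenever $v\notin I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Discard the edges of weight zero and let $W\sim V_z$. We first show that every non-empty
$H'\subseteq H$ satisfies
\begin{equation}\label{hall}
\P(W\text{ contains an edge of }H')\ge2\rho\,w(H').
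\end{equation}
Take $k=\lceil1/(qw(H'))\rceil$ vertex-disjoint copies of $H'$. Choose a copy uniformly, and
then an edge of it with probability proportional to $w$. This edge contains a given non-empty
set $S$ with probability at most $q^{|S|-1}/(kw(H'))\le q^{|S|}$. By Fact \ref{spread} and the
union bound over the copies, the left side of \eqref{hall} is at least
$1/(2k)\ge\min\{1/2,\,qw(H')/4\}$. As $w(H')\le n$ and $\rho\le q/8$, this proves \eqref{hall}.

For $x\in\mathbb R^H$ define
\[
Z_x(W)=1+\sum_{a\in H[W]}e^{x_a},\qquad G(x)=\E\log Z_x(W)-\rho\sum_aw(a)x_a .
\]
By \eqref{hall},
\[
\E\log Z_x(W)\ge\int_0^\infty\P\big(x_a>u\text{ for some }a\in H[W]\big)\,du
\ge2\rho\sum_aw(a)\max\{x_a,0\}.
\]
So $G(x)\ge\rho\sum_aw(a)|x_a|$, and $G$ attains its minimum at some $x$. Put $x_\emptyset=0$.
Given $W$, let $A=a$ with probability $e^{x_a}/Z_x(W)$ for each $a\in H[W]\cup\{\emptyset\}$.
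The equation $\nabla G(x)=0$ is exactly (P2).

If $a,b$ are disjoint, then
\[
\P(A=a,B=b)=\P(W=a\cup b)\,e^{x_a}/Z_x(a\cup b).
\]
Since $Z_x$ is increasing, adding a vertex $v\notin a\cup b$ to $b$ multiplies this probability
by at most $z/(1-z)$. This gives (P3).

Averaging (P3) and using the chain rule, we get
\begin{equation}\label{chain}
\P(J\subseteq B\mid A,\,B\cap I')\le z^{|J|}\qquad\text{for disjoint sets }I',J.
\end{equation}
Conditioning on $A$ and summing over the value $S$ of $A\cap I$ now gives
\[
\P(v\in A,\ I\subseteq W)\le\sum_{S\subseteq I}\rho\,w[S\cup\{v\}]\,z^{|I\setminus S|}
\le\rho(q+z)^{|I|}.\qedhere
\]
\end{proof}

\section{Proof of Lemma \ref{main}(a)}\label{parta}
In this section and the next, put
\[
y=\delta t/L,\qquad z=\eta y .
\]
If $c_0$ is small enough, then $z\ge K_0qL$. Fix an order on $V$, and write $B_{<v}$ for the set
of elements of $B$ that precede $v$.

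We first describe one step. Given a $q$-diffuse $w$, take $A,W,B$ from Lemma \ref{couple}. Let
$R$ be an independent binomial set whose density is chosen so that $\Omega=W\cup R\sim V_y$. The
pair $(W,\Omega)$ is then distributed as in Lemma \ref{flat}. Define
\[
\beta_v=\P(v\in B\mid A,B_{<v}),\qquad d_v=z-\beta_v .
\]
By (P3), $0\le d_v\le z$. Given $(A,W,R)$, let $Q$ contain each $v$ independently with
probability $d_v/(1-\beta_v)$. The new pool is $\Omega'=B\cup Q\cup R$, and it satisfies
\begin{equation}\label{incl}
A\subseteq\Omega,\qquad(\Omega\setminus A)\cup Q\subseteq\Omega'\subseteq\Omega\cup Q .
\end{equation}

\begin{lemma}\label{renew}
The set $\Omega'$ is distributed as $V_y$ and is independent of $A$.
\end{lemma}
\begin{proof}
The set $Q_{<v}$ is a function of $(A,B_{<v})$ and independent coins. Hence
\[
\P(v\in B\cup Q\mid A,B_{<v},Q_{<v})=\beta_v+(1-\beta_v)\frac{d_v}{1-\beta_v}=z .
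\]
So, given $A$, the set $B\cup Q$ is distributed as $V_z$. Finally, $R$ is independent of
$(A,B,Q)$.
\end{proof}

\begin{lemma}\label{rate}
For each $v$, with probability at least $1-n^{-20}$,
\[
\big|\,\E[d_v\mid\Omega]-\rho\,w[\{v\}]\,\big|\le\delta\rho .
\]
\end{lemma}
\begin{proof}
We have $\E d_v=\P(v\in W)-\P(v\in B)=\rho w[\{v\}]$. Put $f(W)=\E[d_v\mid W]/\rho$. Then
$0\le f\le n^{10}$ and $\E[d_v\mid\Omega]=\rho\,\E[f(W)\mid\Omega]$. By Lemma \ref{flat}, it is
enough to check \eqref{global}.

Let $\cG$ be the $\sigma$-field generated by $(A,B_{<v})$, and let $W'=A\cup B_{<v}$. We claim
that
\begin{equation}\label{tilt}
\E\big[d_v\one_{I\subseteq W'}\big]\le\rho(q+z)^{|I|}\qquad\text{for all }I\subseteq V.
\end{equation}
If $v\in I$, then $I\subseteq W'$ implies that $v\in A$ and $I\setminus\{v\}\subseteq W$. In
this case \eqref{tilt} follows from $d_v\le z$ and (P4).

Suppose that $v\notin I$, and put $d_v^*=z-\P(v\in B\mid A,B\setminus\{v\})$. Then $d_v^*\ge0$
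by (P3), and $d_v=\E[d_v^*\mid\cG]$. The event $I\subseteq W'$ lies in $\cG$, and the event
$I\subseteq W$ is determined by $(A,B\setminus\{v\})$. Therefore
\begin{align*}
\E\big[d_v\one_{I\subseteq W'}\big]
&=\E\big[d_v^*\one_{I\subseteq W'}\big]\le\E\big[d_v^*\one_{I\subseteq W}\big]\\
&=z\,\P(I\subseteq W)-\P(v\in B,\ I\subseteq W)=\P(v\in A,\ I\subseteq W).
\end{align*}
The last equality uses (P1). Now (P4) gives \eqref{tilt} again.

By \eqref{chain}, $\P(J\subseteq W\mid\cG)\le z^{|J\setminus W'|}$. (The probability is zero if
$J\setminus W'$ has an element preceding $v$.) Summing over the value $I$ of $J\cap W'$ gives
\[
\E\big[d_v\one_{J\subseteq W}\big]\le\sum_{I\subseteq J}z^{|J\setminus I|}\rho(q+z)^{|I|}
=\rho(q+2z)^{|J|}\le\rho(3z)^{|J|}.\qedhere
\]
\end{proof}

\noindent{\bf Proof of Lemma \ref{main}(a):}
Let $\Omega_0\sim V_y$. Independently, give each vertex $v$ its own Poisson process $\Pi_v$ of
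rate one on $(0,\infty)$, and put $T_{v,0}=0$.

At step $i$ we use the construction above with $w=w_i$. With fresh randomness, sample
$(A_i,B_i,R_i)$ from the conditional law of $(A,B,R)$ given $\Omega=\Omega_{i-1}$. Let
$\beta_{v,i}$ and $d_{v,i}$ be the resulting values of $\beta_v$ and $d_v$. Put
\[
T_{v,i}=T_{v,i-1}+\log\frac{1-\beta_{v,i}}{1-z},\qquad
Q_i=\{v:\Pi_v\text{ has a point in }(T_{v,i-1},T_{v,i}]\},
\]
and $\Omega_i=B_i\cup Q_i\cup R_i$. These intervals have not been examined before. So, given
everything exposed so far, the events $v\in Q_i$ are independent and have the required
probabilities $d_{v,i}/(1-\beta_{v,i})$. Note also that
\begin{equation}\label{hazard}
d_{v,i}\le T_{v,i}-T_{v,i-1}\le\frac{d_{v,i}}{1-z}.
\end{equation}

We claim that $\Omega_i\sim V_y$ conditionally on $A_1,\dots,A_i$. If this holds for $i-1$, then,
given $A_1,\dots,A_{i-1}$, step $i$ is an exact copy of the one-step construction for $w_i$.
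Lemma \ref{renew} then gives the claim for $i$. By (P2), this also shows that $(A_i)$ has the law
prescribed by Procedure 1.

Let $\cF_i$ record everything exposed up to the end of step $i$. Then
$\E[d_{v,i}\mid\cF_{i-1}]$ is the function $\E[d_v\mid\Omega]$ for $w_i$, evaluated at
$\Omega_{i-1}$. By the claim, Lemma \ref{rate} applies conditionally on $A_1,\dots,A_{i-1}$.
There are at most $n^{11}$ pairs $(v,i)$. So, with probability at least $1-n^{-9}$,
\begin{equation}\label{means}
\big|\,\E[d_{v,i}\mid\cF_{i-1}]-\rho\,w_i[\{v\}]\,\big|\le\delta\rho\qquad\text{for all }v,i .
\end{equation}
We have $w_i[\{v\}]\le1$ and $\delta^2t/(2z)\ge20L$. Fact \ref{chernoff} and \eqref{hazard} now
show that, with probability at least $1-n^{-8}$,
\[
T_{v,M}\le\frac{(1+3\delta)t}{1-z}\le(1+5\delta)t\qquad\text{for all }v.
\]
On this event, \eqref{incl} gives
\[
U\subseteq\Omega_0\cup\bigcup_iQ_i\subseteq
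\Omega_0\cup\{v:\Pi_v\text{ has a point in }(0,(1+5\delta)t]\}.
\]
The last set is binomial with density at most $y+(1+5\delta)t\le(1+6\delta)t$. We enlarge it
independently to obtain $X$.\qed

\section{Proof of Lemma \ref{main}(b)}\label{partb}
We first bound the cost of covering the pool.

\begin{lemma}\label{pool}
If $w$ is perfect and $q$-diffuse, then $\E\cov(V_y)\le3\delta t\,w(H)+n^{-18}$.
\end{lemma}
\begin{proof}
Take $A,W,\Omega$ as in the one-step construction, and fix $v$. The function
$f=\P(v\in A\mid W\setminus\{v\})/\rho$ has mean $1$. By (P4), it satisfies \eqref{global} on
the ground set $V\setminus\{v\}$. So Lemma \ref{flat} shows that, with probability at least
$1-n^{-19}$,
\[
\P(v\in A\mid\Omega\setminus\{v\})\ge\rho/2\qquad\text{for all }v.
\]
Since $A\subseteq\Omega$, on the event $v\in\Omega$ we have
$\P(v\in A\mid\Omega)=\P(v\in A\mid\Omega\setminus\{v\})/y$. Thus, with probability at least
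$1-n^{-19}$, the weighting
\[
x(a)=\frac{2y}\rho\,\P(A=a\mid\Omega)\qquad(a\in H)
\]
satisfies $x[\{v\}]\ge1$ for all $v\in\Omega$. Its expected total weight is $2y\,w(H)$. Since
$w$ is perfect, we always have $\cov(\Omega)\le n$. Fact \ref{lovasz} gives
$\E\cov(\Omega)\le2(1+L)y\,w(H)+n^{-18}$, which suffices.
\end{proof}

\noindent{\bf Proof of Lemma \ref{main}(b):}
Run the process of Section \ref{parta} with $w_i=w$ for all $i$. By \eqref{hazard},
\eqref{means} and Fact \ref{chernoff}, with probability at least $1-n^{-8}$ we have
$T_{v,M}\ge(1-3\delta)t$ for all $v$. On this event, \eqref{incl} gives
\[
X:=\{v:\Pi_v\text{ has a point in }(0,(1-3\delta)t]\}\subseteq\bigcup_iQ_i
\subseteq U\cup\Omega_M .
\]
The set $X$ is binomial with density $1-e^{-(1-3\delta)t}\ge(1-4\delta)t$. The expected number
of non-empty $A_i$ is $t\,w(H)$, and $\Omega_M\sim V_y$. Hence
\[
\E\cov(X)\le t\,w(H)+\E\cov(V_y)+n^{-7},
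\]
and Lemma \ref{pool} completes the proof.\qed

\section{Proof of Lemma \ref{delete}}\label{secdel}
Place each vertex independently in $W$, in $Y$, or in neither, with probabilities $\tau$, $\tau$
and $1-2\tau$. The sets $W$ and $Y$ are disjoint, but they are nearly independent in the
following sense.

\begin{lemma}\label{hyper}
Let $\tau\le1/10$, $s\ge2$ and $\gamma=2s\tau\le1$. If $f\ge0$ and $g=\E[f(W)\mid Y]$, then
$\|g\|_s\le\|f\|_{1+\gamma}$.
\end{lemma}
\begin{proof}
Since $s\ge1+\gamma$, the usual tensorization by Minkowski's inequality (see \cite{OD}) reduces
the claim to a single vertex $v$. Normalize so that $f=1+b(\one_{v\in W}-\tau)$. Then
$g=1-u(\one_{v\in Y}-\tau)$, where $u=b\tau/(1-\tau)$. From $f\ge0$ we get $-2\tau\le u\le2$, so
$s(g-1)\le2s\tau\le1$. As $e^x\le1+x+x^2$ for $x\le1$,
\[
\E g^s\le\E e^{s(g-1)}\le1+s^2\tau u^2 .
\]
Thus $\log\|g\|_s\le s\tau u^2$. On the other hand, the inequalities of Jensen and Pinsker give
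\[
\log\|f\|_{1+\gamma}\ge\frac{\gamma}{1+\gamma}\,\E[f\log f]
\ge\frac\gamma2\cdot2u^2(1-\tau)^4\ge\frac{\gamma u^2}2=s\tau u^2.\qedhere
\]
\end{proof}

\noindent{\bf Proof of Lemma \ref{delete}:}
Choose $A\subseteq W$ by Lemma \ref{couple} with $z=\tau$, conditionally independently of $Y$
given $W$. Take $s=20L/\delta$. Since $\tau\le\tau_0$, the number $\gamma=2s\tau$ satisfies
$10\gamma L\le\delta$.

For non-empty $S$ put $m_S=\rho q^{|S|-1}\ge n^{-10|S|}$. The function $\P(S\subseteq A\mid W)$
takes values in $[0,1]$ and has mean at most $m_S$. By Lemma \ref{hyper},
\[
\big\|\P(S\subseteq A\mid Y)\big\|_s\le m_S^{1/(1+\gamma)}\le m_S^{1-\gamma}\le e^{\delta|S|}m_S .
\]
So $\P(S\subseteq A\mid Y)$ exceeds $e^{2\delta|S|}m_S$ with probability at most
$e^{-\delta s|S|}=n^{-20|S|}$. With probability at least $1-2n^{-19}$, this happens for no $S$.
In that case
\[
w'(a)=e^{-2\delta}\rho^{-1}\P(A=a\mid Y)\qquad(a\in H)
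\]
is $e^{2\delta}q$-diffuse, and it is supported on edges disjoint from $Y$. We have
$\E[c\cdot w']=e^{-2\delta}\,c\cdot w$, and $c\cdot w'\le1/\rho$ always. Therefore
$\E\Lambda(Y)\ge e^{-2\delta}\,c\cdot w-2n^{-9}$.\qed

\section{Finishing the proofs of the theorems}\label{finish}

\noindent{\bf Proof of Theorem \ref{th1}:}
For the upper bound, let $\cM$ be a maximum matching of $H[V_p]$ and put $w(A)=\P(A\in\cM)/p$.
At most one edge of $\cM$ contains a given non-empty set $S$, and then $S\subseteq V_p$. So $w$
is $p$-diffuse, and $\E|\cM|=p\,w(H)\le p\lambda_p(H)$.

We prove the lower bound with weights. For $c:H\to[0,1]$, let $\nu_c(X)$ be the maximum total
$c$-weight of a matching in $H[X]$. Let $q=p/K$ and let $w$ be $q$-diffuse. We show that
\begin{equation}\label{weighted}
\E\,\nu_c(V_p)\ge(1-\eps)p\;c\cdot w-1/n .
\end{equation}
This is trivial if $p<n^{-2}$. So assume that $p\ge n^{-2}$, whence $q\ge n^{-8}$. Put
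\[
m=\lceil p/\tau_0\rceil,\qquad\tau=p/m,\qquad
M=\left\lfloor\frac{\tau}{(1+6\delta)\rho}\right\rfloor,\qquad t=M\rho .
\]
Then $m\le n^3$ and $p\tau_0/2\le\tau\le\tau_0$. Since $\rho\le\delta\tau$, we also have
$t\ge(1-7\delta)\tau$. For $C$ large, it follows that $2q\le c_0\delta^3t/L^8$ and
$K_0qL\le\tau$.

Run Procedure 1 with parameter $2q$, taking for $w_i$ a weighting that attains
$\Lambda(A_1\cup\dots\cup A_{i-1})$. The non-empty $A_i$ form a matching in $H[U]$. As
$\Lambda$ is decreasing,
\[
\E\,\nu_c(U)\ge\rho\sum_{i=1}^M\E\Lambda(A_1\cup\dots\cup A_{i-1})\ge t\,\E\Lambda(U).
\]
By Lemma \ref{main}(a), $U$ lies in a copy of $V_\tau$ with probability at least $1-n^{-8}$. The
function $\nu_c$ is increasing, $\Lambda$ is decreasing, and both take values in $[0,n]$. Using
Lemma \ref{delete} in the last step, we obtain
\begin{align*}
\E\,\nu_c(V_\tau)\ge t\,\E\Lambda(U)-n^{-7}&\ge t\,\E\Lambda(V_\tau)-2n^{-7}\\
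&\ge(1-9\delta)\tau\;c\cdot w-3n^{-7}.
\end{align*}
Now give each element of $V_p$ an independent uniform label from $[m]$. The $m$ classes are
disjoint, and each is distributed as $V_\tau$. So $\E\nu_c(V_p)\ge m\,\E\nu_c(V_\tau)$, which
proves \eqref{weighted}. The case $c\equiv1$ is the required lower bound.

Finally, let $p=1$ and $\max c=1$. A single edge shows that $\nu_c(V)\ge1$, so
$1/n\le\eps\nu_c(V)$. Then \eqref{weighted} gives $\nu_c(V)\ge(1-2\eps)\,c\cdot w$. By scaling,
this holds for every $c\ge0$. The convex hull of the indicator vectors of matchings is closed
under decreasing coordinates within $[0,\infty)^H$. By the separating hyperplane theorem, it
therefore contains $(1-2\eps)w$.\qed

\bigskip
\noindent{\bf Proof of Theorem \ref{th2}:}
Let $m=\lceil2/\delta\rceil$, and let $t$ be the least multiple of $\rho$ with
$(1-4\delta)t\ge1/m$. Then $\delta/3\le t\le(1+5\delta)/m\le\delta$, so Lemma \ref{main}(b)
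applies with $q=1/K$. Split $V$ into $m$ classes by independent uniform labels, and cover each
class separately. We may assume that $V\neq\emptyset$, so $w(H)\ge1$. Then
\[
\cov(V)\le m\,\E\cov(V_{1/m})\le(1+3\delta)(1+5\delta)w(H)+mn^{-6},
\]
which is at most $(1+\eps)w(H)$.\qed

\bigskip
\noindent{\bf Proof of Theorem \ref{th3}:}
We apply Theorem \ref{th2} to the hypergraph whose vertices are the edges of $H$ and whose edges
are the non-empty matchings of $H$.

Let $k$ be the largest size of an edge of $H$. We may assume that $k\ge2$. The hypothesis,
applied to an edge of size $k$, shows that $x:=D^{1/4}\ge K^{k-1}$. Form $H'$ by keeping each
edge independently with probability $s=D^{-1/2}$. Call $H'$ \emph{good} if the constant weighting
$1/((1+\eps)sD)$ on $H'$ is $(1/K)$-diffuse.

For $1\le|S|\le k$, the degree of $S$ in $H'$ has mean at most $\mu_S=sDK^{-(|S|-1)}$, and
$\mu_S\ge x$. By the Chernoff bound, this degree exceeds $(1+\eps)\mu_S$ with probability at most
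$e^{-\eps^2x/3}$. From $x\ge K^{k-1}$ we get $\eps^2x\ge L^4x^{3/5}$ and $k\le2\log x$. Hence, for
each edge $A$,
\[
\P(H'\text{ is not good}\mid A\in H')\le s^{-1}n^ke^{-\eps^2x/3}
=x^2n^ke^{-\eps^2x/3}\le1/n\le\eps .
\]

If $H'$ is good, use Theorem \ref{th1} to choose a random matching $\cM\subseteq H'$ that
contains each edge of $H'$ with probability $(1-2\eps)/((1+\eps)sD)$. Otherwise let
$\cM=\emptyset$. With $D'=(1+6\eps)D$, every edge $A$ satisfies
\[
\P(A\in\cM)\ge\frac{(1-\eps)(1-2\eps)}{(1+\eps)D}\ge\frac1{D'} .
\]
Delete edges from $\cM$ independently so that each of these probabilities becomes exactly
$1/D'$. Every non-empty $F\subseteq H$ satisfies
\[
\P(F\subseteq\cM)\le\P(F\subseteq H')\cdot\frac1{sD}=\frac{s^{|F|-1}}D .
\]
So $D'$ times the law of $\cM$, restricted to non-empty matchings, is a perfect $2s$-diffuse
weighting of total weight at most $D'$.

Its ground set $H$ has at most $nD$ elements. Replacing $n$ by $nD$ increases $K$ to at most
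$K(1+\log D)^{10}$. This is at most $1/(2s)$, because $D\ge K^4$ is large. By Theorem \ref{th2},
$H$ is a union of at most $(1+\eps)D'\le(1+8\eps)D$ matchings.\qed

\end{document}
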